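\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Av}{\mathbb{E}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\ex}{\operatorname{ex}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{rem}[theo]{Remark}
\newtheorem*{mainagain}{Theorem \ref{th_main}}
\numberwithin{equation}{section}

\title{On optimal domains for band-limited functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider functions on $\R^d$ with spectrum in a ball and ask which set of given measure can hold the largest part of their energy. This is the multidimensional form of a conjecture of Donoho and Stark. For every $d\ge3$ and every sufficiently large measure, we prove that balls are optimal and that no other measurable set is. The inequality is exact, although the energy left outside the optimal set is exponentially small. As a consequence we obtain the best constant in the Nazarov--Jaming uncertainty principle when one of the two sets is an ellipsoid and the product of their measures is large.
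\end{abstract}
\maketitle

\section{Introduction and results}

\subsection{The concentration problem}
Let $\hat F(\xi)=\int F(x)e^{-2\pi i x\xi}dx$, and let $PW$ be the space of functions in $L^2(\R^d)$ with spectrum in
\[
\Sigma=\{\xi\in\R^d:|\xi|\le 1/(2\pi)\}.
\]
Given a set $\Omega\subset\R^d$ of finite measure, the concentration problem of Landau, Pollak and Slepian \cite{LP,Sl,SP} is to find
\begin{equation}\label{eq_problem}
\lambda_1(\Omega)=\max\Big\{\int_\Omega|F|^2:\ F\in PW,\ \norm{F}_2=1\Big\}.
\end{equation}
If $\Pi$ is the orthogonal projection onto $PW$, then $\lambda_1(\Omega)$ is the largest eigenvalue of the compact operator $T_\Omega=\Pi1_\Omega\Pi$. For a ball $B_R=\{|x|<R\}$ the eigenfunctions are Slepian's generalized prolate spheroidal functions \cite{Sl}.

Problem \eqref{eq_problem} is the model for the theory of time-frequency localization operators. Abreu, Gr\"ochenig and Romero \cite{AGR} open their study of these operators by observing how little is known about the shapes on which a signal can concentrate. The most basic question of this kind is which shape is the best one. For spectrograms with Gaussian window, Nicola and Tilli \cite{NT} proved in all dimensions that it is the ball. See \cite{NRT} for the existence of optimal sets for sums of eigenvalues.

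\subsection{Optimal domains}
For \eqref{eq_problem} the question is much older. Donoho and Stark \cite{DS1} conjectured that intervals are optimal when $d=1$, and they proved it for $|\Omega||\Sigma|\le0.8$ \cite{DS2}. Their rearrangement argument also works for small sets in higher dimensions. It fails for large sets, because the kernel of $\Pi$ oscillates. As far as I know, a solution for $d=1$ has recently been announced by Abreu and Speckbacher; nothing below depends on it.

For large sets in higher dimensions, Jaming's extension \cite{Ja} of Nazarov's theorem \cite{Na} gives $1-\lambda_1(\Omega)\ge ce^{-CR}$ when $|\Omega|=|B_R|$, with unspecified constants. The recent eigenvalue estimates of \cite{KL} concern dilates of a fixed domain. Our main result identifies the optimal set among all measurable sets.

\begin{theo}\label{th_main}
Let $d\ge3$. There is $R_0=R_0(d)$ such that, if $R\ge R_0$ and $\Omega\subset\R^d$ is measurable with $|\Omega|=|B_R|$, then
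\[
\lambda_1(\Omega)\le\lambda_1(B_R).
\]
Equality holds if and only if $\Omega$ is a ball, up to a null set. Moreover, $\lambda_1(B_R)$ is simple, its eigenfunction is radial, and $1-\lambda_1(B_R)\asymp R^{d/2}e^{-2R}$.
\end{theo}

The size of $1-\lambda_1(B_R)$ goes back to Slepian \cite{Sl}; we rederive it along the way. By a change of variables, the theorem applies to every ellipsoid $\Sigma$ as soon as $|\Omega||\Sigma|$ exceeds a dimensional constant. The optimal sets are then homothetic to the polar of the centered copy of $\Sigma$.

\begin{coro}\label{co_up}
Under the hypotheses of Theorem \ref{th_main}, every $F\in L^2(\R^d)$ satisfies
\[
\norm{F}_2^2\le\frac1{1-\sqrt{\lambda_1(B_R)}}\Big(\int_{\Omega^c}|F|^2+\int_{\Sigma^c}|\hat F|^2\Big).
\]
The constant is attained when $\Omega$ is a ball, and it can be lowered for every other $\Omega$.
\end{coro}

Theorem \ref{th_main} does not settle the problem completely. I do not treat $d\le2$, the threshold $R_0$ is not computed, and sets of intermediate measure remain open.

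\subsection{Technical overview}
We restrict an eigenfunction to the lines through a point where its modulus is largest, as in the proof of the Remez inequality of Brudnyi and Ganzburg \cite{BG}. The theorem then follows by averaging a one-dimensional inequality with weight $|t|^{d-1}$. That inequality is false for general band-limited functions. We first show that, on every line, a competitive eigenfunction has a single Gaussian peak. This is the only step that compares different lines.

On a single line we make three transformations. Boole's measure-preserving map \cite{Bo} and the associated averaging operator of Aleksandrov (see \cite{CMR}) replace the section of $\Omega$ by an interval. Passing to the even part centers the interval. A translation in the variable $t^2$ restores the radius $R$. Each transformation produces a gain and an error, and the error is smaller than the gain by a power of $R$. This is how asymptotic estimates lead to an exact inequality.

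\subsection{Organization}
Section \ref{sec_tools} contains the one-dimensional tools, and Section \ref{sec_radial} treats radial functions. Section \ref{sec_tech} proves the estimates just described, which are assembled in Section \ref{sec_proof}. Section \ref{sec_app} gives an application to missing data.

\section{One-dimensional tools}\label{sec_tools}

Throughout, $d\ge3$, $R$ is large in terms of $d$, and $Q=\log R$. The constants $c,C>0$ depend only on $d$ and may change at each occurrence, also in $Q^C$. We write $O(R^{-\infty})$ for a quantity bounded by $C_NR^{-N}$ for every $N$.

\subsection{Restriction to lines}
Let $\omega(t)=|t|^{d-1}$ and $\omega(E)=\int_E\omega$. If $\Av$ denotes the average over $\theta\in S^{d-1}$, then
\begin{equation}\label{eq_polar}
\int_{\R^d}\phi=\frac{|S^{d-1}|}2\,\Av\int_\R\phi(t\theta)\,\omega(t)\,dt .
\end{equation}
Let $\B$ be the space of entire functions of exponential type at most $1$ that are real on $\R$ and satisfy $\norm f_\omega^2=\int f^2\omega<\infty$. If $F\in PW$ is real, then $f_\theta(t)=F(t\theta)$ belongs to $\B$ for almost every $\theta$. Conversely, if $f\in\B$ is even, then $f(|x|)\in PW$ by the Paley--Wiener theorem. For $E\subset\R$ we define the \emph{leakage} and the \emph{excess}
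\[
L_E(f)=\int_{\R\setminus E}f^2\omega,\qquad \ex(E)=\frac{\omega(E)-\omega([-R,R])}{2R^{d-1}} .
\]

\subsection{Boole's map}
Let $E$ be a nonempty finite union of bounded open intervals, and put $2\ell=|E|$. After adding finitely many points we may assume that the intervals have disjoint closures. The rational function $q(z)=\exp\int_E(t-z)^{-1}dt$ maps the upper half-plane into itself. On $\R$ it is negative exactly on $E$, and $q(z)=1-2\ell/z+O(z^{-2})$. Hence $Y=\ell(1+q)/(1-q)$ has the form
\begin{equation}\label{eq_boole}
Y(z)=z-\kappa+\sum_i\frac{v_i}{p_i-z},\qquad v_i>0,\quad p_i\in\R\setminus E,
\end{equation}
and $E=Y^{-1}((-\ell,\ell))$. Note that $|\Im Y(z)|\ge|\Im z|$. The number $v=\sum_iv_i$ vanishes exactly when $E$ is an interval. The symbols $\ell,Y,v$ always refer to the set under discussion.

For real $u$, let $t_j$ be the solutions of $Y(t)=u$, and let $w_j=1/Y'(t_j)>0$. Expanding $(Y(z)-u)^{-1}=\sum_jw_j(z-t_j)^{-1}$ at infinity, and changing variables between consecutive poles, we get
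\begin{equation}\label{eq_mom}
\sum_jw_j=1,\qquad \sum_jw_jt_j^2=(u+\kappa)^2+v,\qquad \int\phi(t)\,dt=\int\sum_jw_j\phi(t_j)\,du .
\end{equation}

\begin{lemma}\label{le_excess}
We have $\ex(E)\ge\ell-R+\ell^{d-2}R^{1-d}\,v$.
\end{lemma}
\begin{proof}
Let $D=E\triangle[-\ell,\ell]$. Since $d\ge3$, we have $|\omega(t)-\ell^{d-1}|\ge\ell^{d-3}|t^2-\ell^2|$. Therefore
\[
\omega(E)-\frac{2\ell^d}d=\int_D|\omega-\ell^{d-1}|\ge\ell^{d-3}\int_D|t^2-\ell^2|=\ell^{d-3}\Big(\int_Et^2-\frac{2\ell^3}3\Big).
\]
By \eqref{eq_mom} the last bracket equals $2\ell(\kappa^2+v)$. Now use $\ell^d-R^d\ge dR^{d-1}(\ell-R)$.
\end{proof}

\subsection{A Cauchy representation}
The principal branch $V=\sqrt{\ell^2-Y^2}$ is holomorphic off $\R\setminus E$. It satisfies $0<V\le\ell$ on $E$, and $\Re V\ge|\Im Y|\ge|\Im z|$.

\begin{lemma}\label{le_cauchy}
Let $f\in\B$. Then $\norm{fe^{-V}}_{L^2(E)}\le2\norm f_{L^2(\R\setminus E)}$. If $E\supset(-r,r)$, then
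\begin{equation}\label{eq_cauchy}
|f(z)e^{-V(z)}|\le Cr^{-d/2}L_E(f)^{1/2},\qquad|z|\le 3r/4 .
\end{equation}
In particular, $L_E(f)\ge c\,r^de^{-2\ell}f(0)^2$.
\end{lemma}
\begin{proof}
By the Paley--Wiener theorem and the bound on $\Re V$, the function $fe^{-V}$ belongs to the Hardy space $H^2$ of both half-planes. It is therefore the Cauchy integral of its jump across $\R$. The jump vanishes on $E$ and is at most $2|f|$ elsewhere. The first claim follows from the boundedness of the Riesz projection, and \eqref{eq_cauchy} from the Cauchy--Schwarz inequality.
\end{proof}

For intervals this is sharp. For large $\ell$, the even function
\[
\chi_\ell(t)=\frac{\cos\big((1-d/\ell)\sqrt{t^2-\ell^2}\big)}{\cosh(\ell-d)}\Big(\frac{\sin(t/\ell)}{t/\ell}\Big)^d
\]
belongs to $\B$ and satisfies $\chi_\ell(z)=1+O(|z|^2/\ell)$ for $|z|\le\sqrt\ell$. Also,
\begin{equation}\label{eq_test}
L_{(-\ell,\ell)}(\chi_\ell)\le C\ell^de^{-2\ell},\qquad c\ell^{d/2}\le\norm{\chi_\ell}_\omega^2\le C\ell^d .
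\end{equation}

\section{Profile of the radial problem}\label{sec_radial}

Define
\[
\eps=\inf_{h\ne0\text{ even}}\frac{L_{(-R,R)}(h)}{\norm h_\omega^2},\qquad m=\int e^{-t^2/R}\omega=\Gamma(d/2)R^{d/2},\qquad A=\eps m,
\]
where $h$ runs over $\B$. Let
\[
G(\ell)=\inf\big\{L_{(-\ell,\ell)}(h)-\eps\norm h_\omega^2:\ h\in\B\text{ even},\ h(0)=1\big\}.
\]

\begin{prop}\label{pr_radial}
We have $A\asymp R^de^{-2R}$ and $G(R)=0$, and the infimum $G(R)$ is attained by a unique function $\psi$. There is $\beta=2+o(1)$ such that, for $0<|\rho|\le\sqrt Q$,
\[
G(R+\rho)>-A\beta\rho\qquad\text{and}\qquad|G(R+\rho)|\le CAe^{2|\rho|}.
\]
\end{prop}
\begin{proof}
Put $U=R^de^{-2R}$. By Lemma \ref{le_cauchy}, the even functions in $\B$ form a Hilbert space with norm $\norm k^2=L_{(-R,R)}(k)$, and $\eps>0$. By \eqref{eq_test}, $A\le CU$.

Write $k(t)=K(t^2)$, $\ell=R+\rho$ and $\sigma=\ell^2-R^2$. The formula $h(t)=K(t^2-\sigma)$ defines a bijection of the even functions in $\B$. Under it, $h(0)$, $L_{(-\ell,\ell)}(h)$ and $\norm h^2_\omega$ become, respectively,
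\begin{align*}
\Lambda_\rho(k)&=K(-\sigma),\qquad\qquad J_\rho(k)=\int_{R^2}^\infty K(s)^2(s+\sigma)^{d/2-1}ds,\\
M_\rho(k)&=\int_0^{R^2/4+\sigma}K(s-\sigma)^2s^{d/2-1}ds+\int_{R^2/4}^\infty K(s)^2(s+\sigma)^{d/2-1}ds .
\end{align*}
These expressions are holomorphic in the complex disc $|\rho|<2\sqrt Q$, if the first integral in $M_\rho$ is taken along a segment. We estimate them there for $\norm k=1$, noting that $e^{|\rho|}=R^{o(1)}$.

Clearly $J_\rho(k)=1+O(|\rho|/R)$. By \eqref{eq_cauchy}, $K(s)=e^{\sqrt{R^2-s}}\mathcal K(s)$ with $|\mathcal K|\le CR^{-d/2}$ for $|s|\le R^2/2$. Hence $|\mathcal K'|\le CR^{-d/2-2}$ for $|s|\le R^2/3$, and
\[
\Lambda_\rho(k)=e^\rho\big(\Lambda_0(k)+O(U^{-1/2}|\rho|/R)\big).
\]
Moreover $\norm{\Lambda_0}\asymp U^{-1/2}$, by \eqref{eq_cauchy} and \eqref{eq_test}.

In the first integral of $M_\rho$ we have
\[
K(s-\sigma)^2=e^{-2s/(\ell+\sqrt{\ell^2-s})}\big(\Lambda_\rho(k)^2+O(U^{-1}|s|R^{-2+o(1)})\big).
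\]
The exponent equals $-(s/R)(1+O(|\rho|/R+|s|/R^2))$, and its real part is at most $-|s|/(2R)$. So this integral equals $m\Lambda_\rho(k)^2+O(mU^{-1}R^{-1+o(1)})$. The second integral is $O(R^Ce^{\sqrt3R})$, by the $L^2$ estimate of Lemma \ref{le_cauchy}, and this is exponentially small after multiplication by $\eps$.

Consequently, the quadratic form $N_\rho=J_\rho-\eps M_\rho+A\Lambda_\rho^2$ is represented by an operator $I+O(R^{-1+o(1)})$ that depends holomorphically on $\rho$. For real $\rho$, the form $N_\rho$ has a unique minimizer on the hyperplane $\Lambda_\rho=1$, and
\begin{equation}\label{eq_G}
G(R+\rho)+A=\langle N_\rho^{-1}\Lambda_\rho,\Lambda_\rho\rangle^{-1}=e^{-2\rho}\norm{\Lambda_0}^{-2}\big(1+O(R^{-1/2})\big).
\end{equation}
With the pairing extended bilinearly, the second equality holds on the whole disc.

The definition of $\eps$ gives $G(R)\ge0$. If $G(R)>0$, then $J_0-\eps M_0=N_0-A\Lambda_0^2$ dominates a positive multiple of $N_0$, and hence of $M_0$. This contradicts the definition of $\eps$. Thus $G(R)=0$, and $A=(1+o(1))\norm{\Lambda_0}^{-2}\asymp U$.

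Finally, Cauchy's estimates applied to the last factor in \eqref{eq_G} show that $G''>0$ for $|\rho|\le\sqrt Q$, and that $\beta=-G'(R)/A=2+o(1)$.
\end{proof}

\section{Some technical estimates}\label{sec_tech}

\subsection{The shape of a competitive function}
\begin{lemma}\label{le_shape}
For each $a\ge1$ there is $b=b(a,d)$ with the following property for large $R$. Suppose that $f\in\B$, $f(0)=1$, $f'(0)=0$, and
\[
E\supset(-R/Q^a,R/Q^a),\quad L_E(f)\le Q^aA,\quad|\ell-R|\le a\log Q,\quad v\le RQ^a .
\]
Then $|Y(0)|\le Q^b$, and $|f(z)e^{R-\sqrt{R^2-z^2}}-1|\le1/2$ for $|z|\le R/Q^b$.
\end{lemma}
\begin{proof}
In this proof $C$ may depend on $a$. Let $\mathcal F=fe^{-V}$ and $|z|\le R/(2Q^a)$. By \eqref{eq_cauchy}, $|\mathcal F(z)|\le Q^Ce^{-R}$, whereas $\mathcal F(0)\ge e^{-\ell}\ge Q^{-C}e^{-R}$. Hence
\[
\mathcal F(z)/\mathcal F(0)=1+O(Q^C|z|/R).
\]
Since $f'(0)=0$, we get $|V'(0)|\le Q^C/R$. But $V'=-YY'/V$, with $Y'(0)\ge1$ and $V(0)\le\ell$. Therefore $|Y(0)|\le Q^C$.

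By \eqref{eq_boole}, $Y'(z)=1+O(Q^C/R)$, and so $Y(z)=z+O(Q^C)$. It follows that $V'(z)=-z/\sqrt{R^2-z^2}+O(Q^C/R)$. Integrate this and use $f(z)=e^{V(z)-V(0)}\mathcal F(z)/\mathcal F(0)$.
\end{proof}

We shall use the following inequality from \cite{BG}. If $P$ is a real polynomial of degree $n$ on $\R^d$ and $D\subset B_1$ has measure at least $|B_1|/2$, then $\sup_{B_1}|P|\le(8d)^n\sup_D|P|$.

\begin{prop}\label{pr_peak}
There is $b=b(d)\ge1$ such that the following holds with $\varrho=R/Q^b$. Let $|\Omega|=|B_R|$, and let $F\in PW$ be real, with
\[
|F|\le F(0)=1,\qquad\int_{\Omega^c}F^2\le\eps\norm F_2^2 .
\]
Then, for every $\theta$, the function $f=f_\theta$ satisfies
\begin{align}
&|f(z)e^{R-\sqrt{R^2-z^2}}-1|\le1/2,&&z\in\C,\ |z|\le\varrho,\label{eq_P1}\\
&f(t)=O(R^{-\infty}),&&t\in\R,\ |t|\ge R^{2/3}.\label{eq_P2}
\end{align}
\end{prop}
\begin{proof}
Replacing $\Omega$ by the superlevel set of $|F|$ with the same measure preserves the hypotheses. Since $F$ is analytic and vanishes at infinity, every line then meets $\Omega$ in finitely many bounded intervals. Note that $\norm F_2^2\le2|\Omega|$.

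\emph{Step 1: there is only one peak.} Fix $N$, and suppose that $|F(x)|\ge R^{-N}$. Consider the lines $t\mapsto x+t\theta$. Let $E_\theta$ be the sections of $\Omega$, of length $2\ell_\theta$. Apply Lemma \ref{le_cauchy} to $E_\theta\cup(-1,1)$ and average with \eqref{eq_polar}. This gives $\Av e^{2(R-\ell_\theta)}\le R^{2N+2d}$, so that $\Av\ell_\theta\ge R-(N+d)Q$ by Jensen's inequality.

We have $\int_\Omega|x'-x|^{1-d}dx'=|S^{d-1}|\,\Av\ell_\theta$, and $|\Omega|=|B_R|$. Consequently,
\begin{equation}\label{eq_riesz}
\int_{\Omega\triangle(x+B_R)}\big||x'-x|^{1-d}-R^{1-d}\big|\,dx'\le C_NQ .
\end{equation}
Outside the shell $||x'-x|-R|\le\sqrt{RQ}$, the integrand is at least $cR^{-d}\sqrt{RQ}$. Hence
\[
|\Omega\triangle(x+B_R)|\le C_NR^{d-1}\sqrt{RQ}.
\]
The same is true for $x=0$. Comparing the two balls, we obtain $|x|\le C_N\sqrt{RQ}$, once $R$ is large in terms of $N$.

This proves \eqref{eq_P2}. Taking $N=d$, it also gives $\norm F_2^2\le C(RQ)^{d/2}$.

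\emph{Step 2: half of the lines are good.} From now on the lines pass through $0$. Put $r=R/Q$. By \eqref{eq_riesz}, $|B_r\setminus\Omega|\le Cr^{d-1}Q\le CR^{d-1}$. Let $E_\theta$ now denote the sections of $\Omega\cup B_r$. Then
\[
\Av\ex(E_\theta)\le C,\qquad\Av L_{E_\theta}(f_\theta)\le Q^CA .
\]
Lemma \ref{le_cauchy} yields $\Av e^{2(R-\ell_\theta)}\le Q^C$, and thus $\Av(R-\ell_\theta)_+\le C\log Q$. By Lemma \ref{le_excess},
\[
\Av\big(|\ell_\theta-R|+\ell_\theta^{d-2}R^{1-d}v_\theta\big)\le C\log Q .
\]
Also $f_\theta'(0)=0$. By Markov's inequality, the hypotheses of Lemma \ref{le_shape} hold, with some $a=a(d)$, on a set of directions of probability at least $1/2$. Let $b'$ be the resulting exponent.

\emph{Step 3: all lines are good.} Near $0$, expand
\[
F(x)e^{R-\sqrt{R^2-|x|^2}}=1+\sum_{n\ge1}P_n(x)
\]
in homogeneous polynomials. For the directions of Step 2, Cauchy's estimates give $|P_n(\theta)|\le(Q^{b'}/R)^n$. Apply the inequality from \cite{BG}, with $D$ the part of the cone over these directions that lies in $B_1$. We get $|P_n(\theta)|\le(8dQ^{b'}/R)^n$ for all $\theta$. This implies \eqref{eq_P1} with $b=b'+1$.
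\end{proof}

We call $f\in\B$ \emph{peaked} if $|f|\le f(0)=1$ on $\R$ and \eqref{eq_P1}, \eqref{eq_P2} hold, with the constants of Proposition \ref{pr_peak}.

\subsection{The energy of a line}
For $f\in\B$ and a measurable set $E$ with $\omega(E)<\infty$, define
\[
\En(f,E)=L_E(f)-\eps\norm f_\omega^2+A\beta\ex(E).
\]
Let $\tau^2=A\beta/(2R^{d-1})\asymp Re^{-2R}$. For fixed $f\neq0$, the set $\{|f|>\tau\}$ minimizes $\En(f,\cdot)$, and it is the only minimizer up to null sets. In the rest of this section we assume that
\begin{equation}\label{eq_H}
f\text{ is peaked},\qquad E=\{|f|>\tau\},\qquad\En(f,E)\le0 .
\end{equation}
Then $E$ is a finite union of bounded intervals, and $E\supset[-\varrho,\varrho]$ by \eqref{eq_P1}. We set
\[
y=Y(0),\qquad\delta=v/\varrho^2 .
\]

\begin{lemma}\label{le_apriori}
Under \eqref{eq_H},
\[
|\ell-R|\le C\log Q,\quad L_E(f)\le QA,\quad v\le RQ,\quad|y|\le Q^C,\quad\delta\le Q^C/R .
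\]
Moreover, $\norm f_\omega^2\le Cm$ and $\int_{|t|\ge R^{2/3}}f^2\omega=O(R^{-\infty})$.
\end{lemma}
\begin{proof}
By \eqref{eq_P1} and \eqref{eq_P2},
\[
\norm f^2_\omega\le\tfrac94m+R^{-d}\omega(E)+L_E(f).
\]
Hence $\En(f,E)\le0$ implies
\[
\tfrac12L_E(f)+A\beta\ex(E)\le3A+\tfrac12A|\ex(E)| .
\]
Since $\ex(E)\ge\ell-R$, it follows that $\ex(E)\le3$ and $L_E(f)\le CA(1+(R-\ell)_+)$. On the other hand, $L_E(f)\ge Q^{-C}Ae^{2(R-\ell)}$ by Lemma \ref{le_cauchy}.

These inequalities give the bounds for $\ell$ and $L_E(f)$. Lemma \ref{le_excess} then bounds $v$ and $\delta$, and Lemma \ref{le_shape} bounds $y$. The last two claims follow from $\omega(E)\le CR^d$, \eqref{eq_P1} and \eqref{eq_P2}.
\end{proof}

\subsection{Reduction to an interval}
\begin{lemma}\label{le_interval}
Assume \eqref{eq_H}, and let $I=(-\ell-y,\ell-y)$. There is $g\in\B$ such that
\[
L_I(g)\le L_E(f)+Q^C\delta A,\qquad\norm{g-f}_\omega\le C\delta\sqrt m,\qquad\sup_{|z|\le1}|g-f|\le C\delta .
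\]
\end{lemma}
\begin{proof}
If $v=0$, then $E=I$ and we take $g=f$. Otherwise let $X=Y-y$, so that $E=X^{-1}(I)$ and
\[
X(z)=z+z\sum_i\frac{v_i}{p_i(p_i-z)},\qquad|p_i|\ge\varrho .
\]
On the disc $|z|\le\varrho/2$ we have $|X(z)-z|\le2\delta|z|$ and $|X'-1|\le4\delta$. Thus $X$ is injective there. Its inverse $t(u)$ is defined for $|u|\le\varrho/4$ and satisfies $t(u)/u=1+O(\delta)$ and $t'(u)=1+O(\delta)$. On this disc, and on the lines $|\Im z|=3$, we also have $|X(z)-z|\le v$.

\emph{Step 1: averaging over preimages.} Let $n=\lfloor d/2\rfloor$, $\nu=2n-d+1\in\{0,1\}$ and $\Phi(z)=z^nf(z)$. Let $\Psi(u)$ be the sum of the residues of $\Phi(z)/(X(z)-u)$.

All the poles lie in the rectangle $|\Im z|<|\Im u|+1$, $|\Re z|<|u|+C_E$, with $C_E$ depending on $E$, and $|X-u|\ge1$ on its boundary. Integrating over this boundary shows that $\Psi$ is entire, of exponential type at most $1$.

For real $u$ we have $\Psi(u)=\sum_jw_j\Phi(t_j)$, where $X(t_j)=u$. By \eqref{eq_mom}, $\sum_jw_jt_j^2=(u+\gamma)^2+v$, where $\gamma=\sum_iv_i/p_i$ and $|\gamma|\le\delta\varrho$. If $u\notin I$, then $|u|\ge R/2$, so that $\sum_jw_j|t_j|^\nu\le(1+C\delta)|u|^\nu$. Since $\Phi(t)^2=f(t)^2\omega(t)|t|^\nu$, the Cauchy--Schwarz inequality and \eqref{eq_mom} give
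\begin{equation}\label{eq_tail}
\int_{\R\setminus I}\big(\Psi(u)/u^n\big)^2\omega(u)\,du\le(1+C\delta)L_E(f).
\end{equation}

\emph{Step 2: comparison of $\Psi$ with $\Phi$.} Let $f^*(t)=\sup_{|z-t|\le4}|f(z)|$. Reproducing $f$ with a band-limited Schwartz function gives $f^*\le C_N|f|*(1+|\cdot|)^{-N}$ for every $N$. By Lemma \ref{le_apriori} and $|f|\le1$,
\begin{equation}\label{eq_star}
\int_{|t|\ge\varrho/17}(f^*)^2\omega=O(R^{-\infty}).
\end{equation}
The same convolution bound shows that $\Phi(z)=O(|z|^{1/2})$ as $z\to\infty$ in the strip $|\Im z|\le3$.

Let $u$ be real, or let $|u|\le2$. By the residue theorem,
\[
\Psi(u)-\Phi(u)=\frac1{2\pi i}\int\Phi(z)\frac{z-X(z)}{(X(z)-u)(z-u)}\,dz,
\]
where the integral runs over the boundary of this strip. Cut the strip along $|\Re z|=\varrho/4$ if $|u|\le\varrho/8$, and along $|\Re z|=\varrho/16$ otherwise. In the first case the only poles in the middle rectangle are $t(u)$ and $u$. In the second case it contains none. Hence
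\begin{equation}\label{eq_split}
\Psi(u)-\Phi(u)=1_{\{|u|\le\varrho/8\}}\big(\Phi(t(u))t'(u)-\Phi(u)\big)+\Xi(u),
\end{equation}
where $\Xi(u)$ is the integral over the boundaries of the two outer half-strips.

On these boundaries $|X(z)-u|\ge1$, $|z-u|\ge1$ and $|X(z)-z|\le v\le R^2$. Therefore
\[
|\Xi(u)|\le CvR^2\int_{|t|\ge\varrho/17}\frac{|t|^nf^*(t)}{(1+|t-u|)^2}\,dt .
\]
Use $|t|^n\le\omega(t)^{1/2}(1+|u|)^{\nu/2}(1+|t-u|)^{1/2}$, Young's inequality and \eqref{eq_star}. We obtain
\begin{equation}\label{eq_Xi}
\sup_{|u|\le2}|\Xi(u)|+\Big(\int_\R\frac{|\Xi(u)|^2}{(1+|u|)^\nu}\,du\Big)^{1/2}=v\,O(R^{-\infty}).
\end{equation}

\emph{Step 3: division by $u^n$.} Let $\chi(u)=\chi_\ell(u+y)$. Then $\chi=1+o(1)$ for $|u|\le2$, and \eqref{eq_test} gives $L_I(\chi)\le Q^CA$ and $\norm\chi_\omega\le R^C$. Let $P$ be the Taylor polynomial of degree $n-1$ of $\Xi/\chi$ at $0$. Its coefficients are real and of size $v\,O(R^{-\infty})$.

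Since $\Phi(t(u))t'(u)$ vanishes to order $n$ at $0$, the function
\[
g(u)=\big(\Psi(u)-P(u)\chi(u)\big)/u^n
\]
is entire. It is real on $\R$ and has type at most $1$. The bound for $L_I(g)$ follows from \eqref{eq_tail} and $L_E(f)\le QA$. By \eqref{eq_split},
\[
g(u)-f(u)=1_{\{|u|\le\varrho/8\}}\Big(f(t(u))\frac{t(u)^n}{u^n}t'(u)-f(u)\Big)+\frac{\Xi(u)-P(u)\chi(u)}{u^n}.
\]
By \eqref{eq_Xi} and the maximum principle, the second term is $v\,O(R^{-\infty})$, both on the unit disc and in the norm $\norm\cdot_\omega$. By \eqref{eq_P1} and Cauchy's estimates, the first term is $O(\delta)$ on the unit disc, and it is at most $C\delta(1+u^2/R)e^{-u^2/(3R)}$ on $\R$. This gives the remaining two bounds, and shows that $g\in\B$.
\end{proof}

\subsection{Reduction to an even function}
Let $g$ be as in Lemma \ref{le_interval}. Write $h(s)=g(s-y)=h_e(s)+h_o(s)$, with $h_e$ even and $h_o$ odd. Put
\[
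T_e=L_{(-\ell,\ell)}(h_e),\qquad\eta^2=L_{(-\ell,\ell)}(h_o)/A,\qquad\Delta=\delta+\eta^2/R,
\]
where $\eta\ge0$.

\begin{lemma}\label{le_even}
We have $|y|\le Q^C(\eta+R\delta)$ and $h_e(0)=1+O(Q^C\Delta)$, where $\Delta\le Q^C/R$. Moreover,
\[
L_I(g)\ge T_e+\eta^2A-Q^C\Delta A,\qquad\norm g_\omega^2\le\norm{h_e}_\omega^2+Q^C\Delta m .
\]
\end{lemma}
\begin{proof}
By convexity and Taylor's formula,
\begin{equation}\label{eq_taylor}
0\le\omega(s-y)-\omega(s)+y\omega'(s)\le Cy^2(|s|+|y|)^{d-3}.
\end{equation}
As $\omega'$ is odd, the left inequality gives
\begin{equation}\label{eq_orth}
L_I(g)\ge T_e+\eta^2A-C\frac{|y|}R\,\eta\sqrt{AT_e}.
\end{equation}
Since $|y|/R=o(1)$, we deduce that $T_e\le Q^CA$ and $\eta\le Q^C$. In particular, $\Delta\le Q^C/R$.

Apply \eqref{eq_cauchy} with the set $(-\ell,\ell)$. It gives
\[
h_e=e^{\sqrt{\ell^2-s^2}-\ell}H_e,\qquad h_o=e^{\sqrt{\ell^2-s^2}-\ell}H_o,
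\]
where $|H_e|\le Q^C$ and $|H_o|\le Q^C\eta$ on the disc $|s|\le3\ell/4$. Since $H_e$ is even and $H_o$ is odd, for $|s|\le\ell/2$ we have
\[
|H_e'(s)|\le Q^C|s|/R^2,\qquad|H_o'(s)|\le Q^C\eta/R,\qquad|H_o(s)|\le Q^C\eta|s|/R .
\]

Now $h(y)=g(0)=1+O(\delta)$. Also $h'(y)=g'(0)=O(\delta)$, because $f'(0)=0$. The first relation yields
\[
h_e(0)=1+O\big(\delta+Q^C(y^2+|y|\eta)/R\big)=1+o(1).
\]
The second then reads $-(1+o(1))y/\ell+O(Q^C\eta/R)=O(\delta)$. This is the bound for $y$. Together with $R\delta\le Q^C$, it implies
\begin{equation}\label{eq_y}
(y^2+|y|\eta)/R\le Q^C\Delta .
\end{equation}
The claims about $h_e(0)$ and $L_I(g)$ follow, the latter from \eqref{eq_orth}.

Finally, \eqref{eq_taylor} gives
\[
\norm g_\omega^2\le\norm{h_e}_\omega^2+\norm{h_o}_\omega^2+2|y|\int|h_eh_o\omega'|+Cy^2\int h^2(|s|+|y|)^{d-3}.
\]
For real $|s|\le\ell/2$ we have $|h_e|\le Q^Ce^{-s^2/(2\ell)}$ and $|h_o|\le Q^C\eta(|s|/R)e^{-s^2/(2\ell)}$. On $|s|\ge\ell/2$, Lemma \ref{le_cauchy} bounds the $L^2(\omega)$ norms of $h_e$ and $h_o$ by $e^{-R/10}$ and $\eta e^{-R/10}$. So the last three terms add up to at most $Q^C(\eta^2+|y|\eta+y^2)m/R$. Now apply \eqref{eq_y}.
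\end{proof}

\section{Proof of the main results}\label{sec_proof}

We first prove the inequality on a line.

\begin{prop}\label{pr_line}
If $f$ is peaked and $\omega(E)<\infty$, then $\En(f,E)\ge0$. Equality holds only if $f=\psi$ and $E=(-R,R)$ up to a null set.
\end{prop}
\begin{proof}
Since $\{|f|>\tau\}$ is the unique minimizer of $\En(f,\cdot)$, it suffices to show that \eqref{eq_H} forces $f=\psi$ and $E=(-R,R)$. Indeed, this pair has energy $G(R)=0$.

Assume \eqref{eq_H}, and put $\rho=\ell-R$. By Lemma \ref{le_apriori}, $|\rho|\le C\log Q\le\sqrt Q$. By Lemma \ref{le_excess}, $\ex(E)\ge\rho+v/(2R)$. Lemma \ref{le_interval} gives $\norm f^2_\omega\le\norm g_\omega^2+C\delta m$. Combining these facts with Lemmas \ref{le_interval} and \ref{le_even}, and recalling that $\eps m=A$, we find
\[
\En(f,E)\ge T_e-\eps\norm{h_e}_\omega^2+A\beta\rho+A\Big(\eta^2+\frac v{2R}-Q^C\Delta\Big).
\]
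By the definition of $G$, Lemma \ref{le_even} and the bound $|G(\ell)|\le Q^CA$,
\[
T_e-\eps\norm{h_e}_\omega^2\ge h_e(0)^2G(\ell)\ge G(\ell)-Q^C\Delta A .
\]
Since $\Delta\le Q^CR^{-1}(\eta^2+v/R)$, the errors are absorbed, and
\[
0\ge\En(f,E)\ge\big(G(R+\rho)+A\beta\rho\big)+\frac A2\Big(\eta^2+\frac v{2R}\Big).
\]
By Proposition \ref{pr_radial}, this forces $\rho=\eta=v=0$. Then $\delta=0$, and $y=0$ by Lemma \ref{le_even}. So $E=(-R,R)$ and $f=g=h_e$. Thus $f$ attains $G(R)$, which means that $f=\psi$.
\end{proof}

\begin{rem}
{\rm Some condition on the shape of $f$ is needed. Since $d\ge3$, we have $\tau^2\ll\eps$. Each point where $f$ is close to $1$ therefore contributes negatively to $\En$, so long plateaus lower the energy. Proposition \ref{pr_peak} rules them out for large $R$. An argument of this type for all $R$ would need a substitute for that step.}
\end{rem}

\begin{mainagain}
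Let $d\ge3$, $R\ge R_0(d)$ and $|\Omega|=|B_R|$. Then $\lambda_1(\Omega)\le\lambda_1(B_R)$, with equality exactly when $\Omega$ is a ball up to a null set. The eigenvalue $\lambda_1(B_R)$ is simple, its eigenfunction is radial, and $1-\lambda_1(B_R)\asymp R^{d/2}e^{-2R}$.
\end{mainagain}
\begin{proof}
Suppose that $F\in PW$ is real and nonzero, and that
\begin{equation}\label{eq_comp}
\int_{\Omega^c}F^2\le\eps\norm F_2^2 .
\end{equation}
The function $F$ is continuous and vanishes at infinity. After translating $F$ and $\Omega$ and multiplying $F$ by a constant, we may assume that $|F|\le F(0)=1$. By Proposition \ref{pr_peak}, $f_\theta$ is peaked for almost every $\theta$.

Let $E_\theta=\{t:t\theta\in\Omega\}$. Since $|\Omega|=|B_R|$, \eqref{eq_polar} gives $\Av\ex(E_\theta)=0$. Therefore
\[
\Av\,\En(f_\theta,E_\theta)=\frac2{|S^{d-1}|}\Big(\int_{\Omega^c}F^2-\eps\norm F_2^2\Big)\le0 .
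\]
By Proposition \ref{pr_line}, for almost every $\theta$ we have $f_\theta=\psi$ and $E_\theta=(-R,R)$ up to a null set. Hence $F(x)=\psi(|x|)$, $\Omega=B_R$ up to a null set, and equality holds in \eqref{eq_comp}.

The operator $T_\Omega$ commutes with complex conjugation, so its eigenspaces are spanned by real functions. We have thus shown that $1-\lambda_1(\Omega)>\eps$ unless $\Omega$ is a ball. We have also shown that $1-\lambda_1(B_R)=\eps$, with eigenspace spanned by $\psi(|x|)$. Finally, $\eps=A/m\asymp R^{d/2}e^{-2R}$ by Proposition \ref{pr_radial}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{co_up}]
The bracket in the statement equals $\langle(2-1_\Omega-\Pi)F,F\rangle$. For two orthogonal projections, not both zero, the norm of the sum is $1$ plus the norm of the product. Hence $\norm{1_\Omega+\Pi}=1+\sqrt{\lambda_1(\Omega)}$, and the best constant for $\Omega$ is $(1-\sqrt{\lambda_1(\Omega)})^{-1}$. It is attained by $F+\lambda_1(\Omega)^{-1/2}1_\Omega F$, where $F$ is a top eigenfunction of $T_\Omega$. Now apply Theorem \ref{th_main}.
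\end{proof}

\section{Recovery of missing data}\label{sec_app}

Donoho and Stark \cite{DS1} were motivated by the following problem. A signal $F\in PW$ is lost on $\Omega$, and it is observed elsewhere with an additive error $N\in L^2(\Omega^c)$. The least squares reconstruction is
\[
\widetilde F=(I-T_\Omega)^{-1}\Pi\big(1_{\Omega^c}(F+N)\big).
\]
Theorem \ref{th_main} determines the worst case when only the amount of missing data is known.

\begin{coro}
Let $d\ge3$, $R\ge R_0(d)$ and $|\Omega|\le|B_R|$. Then
\[
\norm{\widetilde F-F}_2\le(1-\lambda_1(B_R))^{-1/2}\norm N_2 .
\]
The constant is of order $R^{-d/4}e^R$. Equality occurs for some $N\ne0$ if and only if $\Omega$ is a ball of radius $R$, up to a null set.
\end{coro}
\begin{proof}
Let $\mathcal R:PW\to L^2(\Omega^c)$ be the restriction map. Then $\mathcal R^*\mathcal R=I-T_\Omega$ and $\widetilde F-F=(\mathcal R^*\mathcal R)^{-1}\mathcal R^*N$. This operator has norm $(1-\lambda_1(\Omega))^{-1/2}$, and the norm is attained.

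If $|\Omega|=|B_R|$, apply Theorem \ref{th_main}. If $|\Omega|<|B_R|$, enlarge $\Omega$ to a set of measure $|B_R|$ that is not a ball. This does not decrease $\lambda_1$, so the inequality is strict.
\end{proof}

\end{document}
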